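\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\epsilon}
\newcommand{\nn}{\mathbf n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\inte}{int}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Quest}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title[Chaotic geodesics on a K3]{Chaotic Geodesics on K3 Surfaces near the Orbifold Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the geodesic flow of a Ricci-flat K3 surface can have positive entropy with respect to the Liouville measure. This holds on an open subset of the moduli space, containing Kummer surfaces with small exceptional curves over a long torus. For these metrics the flow is Bernoulli and has no vanishing transverse Lyapunov exponent on a set of almost full measure. We also compute the exponents and the entropy to leading order.
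\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Yau's theorem \cite{Yau} provides a K3 surface with Ricci-flat metrics, but says little about their geometry. Much of what is known comes from degenerations. The classical one is the Kummer construction of Page \cite{Page} and Gibbons--Pope \cite{GP}, where the singular points of $\T^4/\{\pm1\}$ are replaced by small Eguchi--Hanson spaces. Lye \cite{Lye} used Kobayashi's estimates \cite{Kob} for these metrics to restrict their stable closed geodesics, in connection with a conjecture of Gao and Douglas \cite{GD}. Such geodesics are exceptional, since the curvature vanishes along them \cite{BY}. The present article is about the typical geodesic.

\begin{Def}
Let $(M^n,g)$ be a compact Riemannian manifold and $\mathfrak m$ the normalized Liouville measure on its unit tangent bundle. Along $\mathfrak m$-almost every geodesic the normal Jacobi fields have exponential growth rates $\pm\chi_1,\dots,\pm\chi_{n-1}$ with $\chi_i\geq0$, the \textbf{Lyapunov exponents}. The \textbf{Liouville entropy} $h(g)$ is the Kolmogorov--Sinai entropy of the geodesic flow with respect to $\mathfrak m$.
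\end{Def}

\begin{Thm}[\cite{Pesin}, \cite{KB}]\label{Thm:Pesin}
One has $h(g)=\int\sum_i\chi_i\,d\mathfrak m$. On any ergodic component of positive measure where all $\chi_i$ are positive, the geodesic flow is Bernoulli.
\end{Thm}

The entropy vanishes for flat metrics and is positive in negative curvature. For a Ricci-flat metric the Jacobi operator is trace-free, so focusing and defocusing always occur together and comparison arguments do not decide the matter. Every metric on a K3 surface has positive \emph{topological} entropy \cite[Chapter 5]{Pat}, but this could be due to a null set of geodesics. Afkhami-Jeddi, Ashmore and C\'ordova \cite[Section 1.3]{AAC} found random matrix statistics in numerically computed Calabi--Yau spectra and suggested that the geodesic flow is ergodic and chaotic. This leads to the following.

\begin{Quest}
Is there a compact Ricci-flat manifold with $h(g)>0$? Can the geodesic flow of a Calabi--Yau manifold be ergodic and hyperbolic on a set of large measure?
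\end{Quest}

We answer both parts affirmatively.

\begin{Thm}\label{Thm:Open}
The Liouville entropy is positive on a non-empty open subset of the moduli space of Ricci-flat metrics on the K3 surface.
\end{Thm}

This follows from a more precise statement. Let $\Lambda\subset\R^3$ be a lattice and $\T=\R^3/2\Lambda$. Let $X$ be the Kummer surface of the torus $\T\times\R/2L\Z$, with the Ricci-flat metric $\tilde g=\tilde g_{\ep,L}$ described in Section \ref{Sec:Kummer}. Its exceptional curves have area $\pi\ep^2$.

\begin{Thm}\label{Thm:Main}
Let $0<\vartheta<1$. There is $\ep_0>0$ such that for $\ep<\ep_0$ and $L\geq L_0(\vartheta,\ep)$ the following holds for $\tilde g_{\ep,L}$, and for every metric in a $C^\infty$-neighbourhood of it.
\begin{enumerate}
\item The geodesic flow is Bernoulli on an invariant set $\mathcal A$ with $\mathfrak m(\mathcal A)>1-\vartheta$.
\item On $\mathcal A$, each of $\chi_1,\chi_2,\chi_3$ is within a factor $1\pm\vartheta$ of $\dfrac4{3\pi}\dfrac{\log L}L$.
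\item The Liouville entropy is within a factor $1\pm\vartheta$ of $\dfrac4\pi\dfrac{\log L}L$.
\end{enumerate}
\end{Thm}

We are not aware of an earlier compact Ricci-flat manifold with positive Liouville entropy. Metrics of positive entropy on the two-sphere were built by Donnay \cite{Don} and Burns--Gerber \cite{BG}, and very recently also in positive curvature \cite{Spheres}. Those constructions shape the metric locally, which the Einstein equation does not allow.

The closest earlier work is the proof by OpenAI \cite{OA} that the standard map of the two-torus has positive metric entropy for large parameters, and its quantitative version by Slijep\v cevi\'c \cite{Sl}. We reduce the geodesic flow to a six-dimensional relative of the standard map, with $L$ as the large parameter, and take two ideas from \cite{OA}. The first is that two rapidly growing orbit segments rarely cancel. Section \ref{Sec:Cancel} follows the plan of \cite[Sections 3--4]{OA}: matched scales, an approximate polynomial identity, a Hausdorff limit and a covering argument. The second is that finite-time stable and unstable manifolds make past and future nearly independent. Closing the argument by a quadratic inequality appears in \cite{Sl}. No result of these papers applies to our map, for the following reasons.

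\begin{itemize}
\item The map is not explicit, and it is singular along trapped geodesics.
\item Cancellations must be excluded by an asymmetry between past and future, although the flow is reversible. We find one in the complex singularities of the Eguchi--Hanson tails (Proposition \ref{Prop:Asym}).
\item The momentum hardly changes in one step. It is randomized by rare passages close to the exceptional curves (Proposition \ref{Prop:Mix}).
\item The multiscale arguments of \cite{OA} and \cite{Sl} use the tree-like geometry of $SL(2,\R)$, which $Sp(6,\R)$ lacks. We replace them by a direct induction (Theorem \ref{Thm:Induction}).
\end{itemize}

Section \ref{Sec:Kummer} describes the metrics and a return map. Section \ref{Sec:Scatter} studies the scattering of geodesics by one half of $X$. Theorem \ref{Thm:Main} is proved in Section \ref{Sec:Hyp}, using a cancellation estimate whose proof is Section \ref{Sec:Cancel}. The appendices contain the gluing estimates and the bounds near the singularities of the return map.

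A word on constants. After $\vartheta$, the parameters are chosen in the order $\eta,\delta,p_1,\ep,L$. The letter $C$ denotes an absolute constant, and subscripts show further dependence. The constants $c>0$ and those in $O(\cdot)$ and $\asymp$ may depend on all parameters except $L$, but never on an orbit or on the number of iterates. The symbol $o(1)$ refers to $L\to\infty$, with the same uniformity.

\section{The Kummer Construction}\label{Sec:Kummer}

Identify $\R^3\times\R\ni y=(x,t)$ isometrically with $\C^2$, with flat metric $g_0$ and complex structure $I$. The K3 surface $X$ is the minimal resolution of $(\T\times\R/2L\Z)/\{\pm1\}$. It has eight exceptional curves over $t=0$ and eight over $t=L$. Each half is modelled on the \textbf{cap} $Y$, the minimal resolution of $(\T\times\R)/\{\pm1\}$.

\subsection{Estimates}
The Eguchi--Hanson potential at scale $\ep$ is
\begin{equation}\label{eq:EH}
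\sqrt{\ep^4+|y|^4}-\ep^2\operatorname{arsinh}\frac{\ep^2}{|y|^2}=|y|^2-\frac{\ep^4}{2|y|^2}+O(\ep^8|y|^{-6}).
\end{equation}
Put $r(y)=\dist(y,\Lambda\times\{0\})$. Summing the tails of \eqref{eq:EH} gives the tensor
\[
h(v,v)=-\frac18\sum_{\lambda\in\Lambda}(\partial_v^2+\partial_{Iv}^2)|y-\lambda|^{-2}.
\]

\begin{Prop}\label{Prop:Metric}
For small $\ep$ there is a complete Ricci-flat K\"ahler metric $g_\ep$ on $Y$ with the following properties. Near each exceptional curve, $\ep^{-2}g_\ep$ converges smoothly on compact sets to the Eguchi--Hanson metric as $\ep\to0$. On $\{r\geq\ep\}$,
\begin{equation}\label{eq:Metric}
|\nabla^kh|\leq C_{k,\Lambda}r^{-4-k},\qquad|\nabla^k(g_\ep-g_0-\ep^4h)|\leq C_{k,\Lambda}\ep^5r^{-5-k}.
\end{equation}
On the end, $g_\ep-g_0$ has a potential which decays exponentially with all derivatives.

Cut this potential off in $L/4\leq|t|\leq L/3$ and join two copies of the result to a K\"ahler metric $g$ on $X$. For fixed $\ep$, the Ricci-flat metric $\tilde g$ in the class of $g$ satisfies $\|\tilde g-g\|_{C^k}=O(e^{-cL})$ for every $k$.
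\end{Prop}

The metrics $g_\ep$ are those of Biquard and Minerbe \cite{BM}, and the doubling is as in \cite[Section 5]{CC}. We derive the estimates in Appendix \ref{App:Metric}.

From now on $X$ carries any family of metrics $g'_L$ with $\|g'_L-g\|_{C^k}=O(e^{-cL})$ for every $k$. We prove the conclusions of Theorem \ref{Thm:Main} for each such family and large $L$. They then hold, for large $L$, for all metrics within $e^{-L}$ of $\tilde g$ in $C^{\lfloor L\rfloor}$, since a sequence of counterexamples would belong to such a family.

\subsection{The return map}
Let $B\subset\R^3$ be the open unit ball, $\nu(p)=\sqrt{1-|p|^2}$ and $v(p)=(p,\nu(p))$. A point $(x,p)\in\T\times B$ stands for the upward line $(x,0)+sv(p)$. Exactly one geodesic of $Y$ is asymptotic to this line as $s\to-\infty$. If it is asymptotic as $s\to+\infty$ to the line $(x',p')$, up to the action of $-1$ and a shift of $s$, we put $S(x,p)=(x',p')$. The \textbf{scattering map} $S$ is smooth and injective on an open set, and preserves $\omega=dx\wedge dp$. We let it act on $Z=\T\times B\times\Z/2$, where the last factor labels the cap and is fixed by $S$. Given $p_1<1$, put
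\[
\Omega=\{z\in Z:\ S(z)\text{ is defined},\ |p|<p_1,\ |p'|<p_1,\ \det\partial_xp'\neq0\}.
\]
Choose $\mathcal H\in C_c^\infty(\R^3)$ equal to $-\nu$ on $\{|p|\leq p_1\}$, and set
\[
T(x,p,i)=(x+L\nabla\mathcal H(p),p,i+1),\qquad\iota(x,p,i)=(-x,p,i).
\]
For $|p|\leq p_1$ the map $T$ describes free flight from one cap to the other. The map $\iota$ is time reversal, and $\iota^*\omega=-\omega$.

Let $\Sigma\subset X$ be the image of $\{t=L/2\}$. A unit vector transverse to $\Sigma$ has a unique upward lift, based at $t=-L/2$ or $t=L/2$. Record its base point $x_\Sigma$, the restriction $p$ of its dual covector to $\Sigma$, and the cap $i$ it is heading for. We use the coordinates $z=(x_\Sigma+\frac L2\nabla\mathcal H(p),p,i)$. They identify the section with a set differing from $Z$ by volume $o(1)$, and we write $\mu$ for normalized Lebesgue measure on either set. The first return map $f$ is symplectic, preserves $\mu$, and is smooth on an open set of full measure. Define
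\[
S_L=T^{-1}f,\qquad R=\iota S_L.
\]
By Proposition \ref{Prop:Metric}, $S_L\to S$ in $C^\infty_{loc}(\Omega)$. Reversing the velocity on $\Sigma$ is the map $T\iota$, which therefore conjugates $f$ to $f^{-1}$. Together with $\iota T\iota=T^{-1}$ this gives
\begin{equation}\label{eq:Rev}
R^2=\mathrm{id},\qquad RfR=f^{-1},\qquad S_LR=\iota,\qquad Rf^{-k}=f^{k-1}T\iota .
\end{equation}

To measure how singular $f$ is, let $L^{-w(z)}$ be the supremum of all $\varrho\leq1$ such that $f$ is smooth on the ball of radius $\varrho$ about $z$, with
\[
\|DS_L\|\leq1/\varrho,\qquad\|D^kf\|\leq L/\varrho\quad(1\leq k\leq4)
\]
on this ball. The function $L^{-w}$ is $1$-Lipschitz, and $w=O(1/\log L)$ on compact subsets of $\Omega$. The following is proved in Appendix \ref{App:Param}.

\begin{Lem}\label{Lem:Weight}
Assume that $\Omega$ contains a compact set $K$ with $\mu(K)\geq1-\delta^2$, and let $L$ be large. Then $\int w\,d\mu\leq C\delta$. Moreover, let $A$ be $f$-invariant with $\mu(A^c)\leq\beta^2$, where $\beta\geq\delta$ is small, and let $\mathcal A$ be the union of the flow lines through $A$. Then $\mathfrak m(\mathcal A)\geq1-C\beta$, the mean return time on $A$ is within a factor $1\pm C\beta$ of $3\pi L/4$, and $\int_{\mathcal A^c}\sum\chi_i\,d\mathfrak m\leq C\beta L^{-1}\log L$.
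\end{Lem}

\section{Scattering by a Cap}\label{Sec:Scatter}

In the first three subsections $L$ plays no role, and implied constants are independent of $\ep$.

\subsection{Distant encounters}
Let $\pi_v$ be the orthogonal projection onto $v^\perp$, where $v=v(p)$. Put $\nn=Iv\in v^\perp$ and $\phi_\nn(y)=\partial_\nn^2|y|^{-1}$ for $y\in v^\perp$. Define
\[
\Psi(x,p)=-\frac\pi{16}\sum_{\lambda\in\Lambda}\nabla_x\big[\phi_\nn(\pi_v(x-\lambda))\big].
\]
The series converges absolutely and is real analytic for $x\notin\Lambda$. At $y=\nn$ the Hessian of $\phi_\nn$ has eigenvalues $24,-12,-12$. Hence $\det\Hess\phi_\nn\not\equiv0$, and letting $x\to0$ shows $\det\partial_x\Psi(\cdot,p)\not\equiv0$ for each $p$.

\begin{Lem}\label{Lem:Far}
Given $p_1$, there is $b_0$ such that $S$ is defined whenever $|p|\leq p_1$ and $b=\dist(x,\Lambda)\geq b_0\ep$. On this set
\begin{equation}\label{eq:Far}
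\partial_x^k\partial_p^l(p'-p-\ep^4\Psi)=O(\ep^5b^{-5-k}),
\end{equation}
and $\det\partial_xp'\neq0$ almost everywhere.
\end{Lem}

\begin{proof}
Along the incoming line we have $r\asymp b+|s|$. Rescale lengths by $1/b$, use $t$ as time, and use $(x-tp/\nu,p)$ as coordinates. By \eqref{eq:Metric}, the Hamiltonian and all its derivatives are then $O((\ep/b)^4(1+|t|)^{-4})$ near the given line. Replacing $g_\ep-g_0$ by $\ep^4h$ and keeping the linear term changes them by $O((\ep/b)^5(1+|t|)^{-5})$. First order perturbation theory gives \eqref{eq:Far} with $\Psi=\frac12\int\nabla_xh(v,v)\,ds$, integrated over the line. The term with $\partial_v^2$ integrates to zero, and $\int|y+sv|^{-2}ds=\pi/|\pi_vy|$. This yields the stated $\Psi$.

Consider sequences with $\ep/b\to0$. By \eqref{eq:Far}, the functions $\xi\mapsto b^5\ep^{-4}\partial_xp'(x+b\xi,p)$ subconverge smoothly near $0$. The limit is a rescaled translate of $\partial_x\Psi$ or of its singular term, so its determinant is analytic and not identically zero. Thus for large $b_0$ the function $\det\partial_xp'$ nowhere vanishes to infinite order. Its zero set lies in a countable union of hypersurfaces.
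\end{proof}

\subsection{An asymmetry}
On $\Omega$ the Lagrangian plane $\ker dp'$ is the graph $dx=G\,dp$ of the symmetric matrix
\[
G=-(\partial_xp')^{-1}\partial_pp'.
\]
A \textbf{profile} at $(x,p)$ is a germ $q(s)=\ip{G(x+se,p)a}a$ with $e,a\in\R^3\setminus\{0\}$.

\begin{Prop}\label{Prop:Asym}
For every $\delta>0$ there is a compact set $K\subset Z$ with $\mu(\inte K)\geq1-\delta^2$ such that the following holds for $p_1$ close to $1$ and small $\ep$. We have $K\subset\Omega$. If $q$ is a profile at a point of $K$, or a sum of two such profiles, then some derivative of $q$ of order at least three is non-zero at $0$.
\end{Prop}

\begin{proof}
Call $(x,p)$ \emph{generic} if $x\notin\Lambda$, $\det\partial_x\Psi\neq0$, and the ten coefficients of the quadratic polynomial $N(\lambda)=|\pi_v(x-\lambda)|^2$ on $\Lambda\cong\Z^3$ are linearly independent over $\mathbb Q$. Since $N(\lambda)=|x-\lambda|^2-\ip p{x-\lambda}^2$, these coefficients are linearly independent polynomials in $(x,p)$. So almost every point is generic. Let $K_0$ be a compact set of generic points with $\mu(K_0)\geq1-\delta^2$.

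Near $K_0$, Lemma \ref{Lem:Far} gives $\ep^4G\to-(\partial_x\Psi)^{-1}$ smoothly. After identifying $\R^3$ with $v^\perp$ by a multiple of $\pi_v$, a profile of this limit has the form
\[
q(s)=\ip{\mathcal S(s)^{-1}a}a,\qquad\mathcal S(s)=\sum_\lambda\Hess\phi_\nn(b_\lambda+se).
\]
Here $|e|=1$, $a\neq0$, and $b_\lambda$ is a fixed multiple of $\pi_v(x-\lambda)$. We first show that at generic points neither $q$ nor a sum $q+q'$ of two such functions is a polynomial.

\noindent\textbf{Step 1 -- Branch points:}
Extend $\ip\cdot\cdot$ complex bilinearly and put $\Delta_\lambda(s)=\ip{b_\lambda+se}{b_\lambda+se}$. If the component $b_\lambda^\perp$ orthogonal to $e$ is non-zero, $\Delta_\lambda$ has a simple root $s_\lambda$ in the upper half-plane. These roots are distinct, because $|s_\lambda|=|b_\lambda|$ and $N$ is injective on $\Lambda$. The function $q$ continues meromorphically along all paths in the upper half-plane which avoid them. Put $y_\lambda=b_\lambda+s_\lambda e=b_\lambda^\perp+i|b_\lambda^\perp|e$.

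Let $y\in\C^3$ be bounded, with $\Delta=\ip yy\to0$ and $\zeta=\ip y\nn$ bounded away from $0$. We have $\phi_\nn=3\zeta^2\Delta^{-5/2}-\Delta^{-3/2}$. To leading order, its Hessian takes the values
\[
36\zeta^2\Delta^{-5/2},\qquad60\zeta^3\Delta^{-7/2},\qquad105\zeta^4\Delta^{-9/2}
\]
on the pairs $(y,y)$, $(y,\nn)$, $(\nn,\nn)$. The determinant of this block is asymptotic to $180\zeta^6\Delta^{-7}$. The vector $y\times\nn$ is an eigenvector, with eigenvalue asymptotic to $-15\zeta^2\Delta^{-7/2}$. So the inverse Hessian is $\frac7{12}\zeta^{-2}\Delta^{5/2}yy^T+O(|\Delta|^{7/2})$. The other terms of $\mathcal S$ are bounded near $s_\lambda$. Hence, if $\ip{y_\lambda}\nn\neq0$,
\begin{equation}\label{eq:Branch}
\lim_{s\to s_\lambda}\frac{q(s)}{\Delta_\lambda(s)^{5/2}}=\frac7{12}\frac{\ip{y_\lambda}a^2}{\ip{y_\lambda}\nn^2}.
\end{equation}
For $\lambda$ outside finitely many planes this limit is defined and non-zero, so $q$ is not meromorphic at $s_\lambda$. In particular $q$ is not a polynomial.

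\noindent\textbf{Step 2 -- Sums:}
Assume $q+q'$ is a polynomial, and mark the data of $q'$ by primes. For $\lambda$ as in Step 1 there must be a $\lambda'$ with $s'_{\lambda'}=s_\lambda$. This means
\begin{equation}\label{eq:Match}
|b'_{\lambda'}|=|b_\lambda|,\qquad\ip{b'_{\lambda'}}{e'}=\ip{b_\lambda}e.
\end{equation}
By genericity, each monomial of degree at most two in $\lambda'$ is obtained from $|b'_{\lambda'}|^2$ by a fixed $\mathbb Q$-linear functional on $\R$. By \eqref{eq:Match} it is therefore a polynomial of degree at most two in $\lambda$. This applies to each coordinate of $\lambda'$ and to its square, on a Zariski dense set of $\lambda$. So $\lambda'$ is an affine function of $\lambda$. By \eqref{eq:Match} again, $b_\lambda\mapsto b'_{\lambda'}$ is a linear isometry taking $e$ to $e'$. We use it to identify the two spaces.

Now $\Delta'_{\lambda'}=\Delta_\lambda$. Their square roots agree along every path, both being positive at $s=0$. By \eqref{eq:Branch},
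\[
\ip ya\ip y{\nn'}=\pm i\ip y{a'}\ip y\nn
\]
at $y=y_\lambda$, for all $\lambda$ outside finitely many planes. These $y_\lambda$ give infinitely many points of the projective conic $\ip yy=0$. So, for one choice of sign, the difference of the two sides is a complex multiple of $\ip yy$. Taking real parts, $\ip ya\ip y{\nn'}$ is a multiple of $\ip yy$. This is impossible for a non-zero quadratic form of rank at most two.

\noindent\textbf{Step 3 -- Perturbation:}
Let $K$ be a small compact neighbourhood of $K_0$. If no such choice works, there are counterexamples with $\ep\to0$ and base points tending to $K_0$. Normalize $e,a,e',a'$ to unit length, pass to convergent subsequences, and let $q_k,q'_k$ be the derivatives at $0$ of $\ep^4$ times the normalized profiles. By Step 1, infinitely many $q_k$ and infinitely many $q'_k$ have non-zero limits. This excludes a single profile. For a sum we have $q_k+\kappa\tau^kq'_k=0$ for all $k\geq3$, with $\kappa,\tau>0$. Take $3\leq k<l$ with $\lim q_k\neq0\neq\lim q'_l$. Then $\kappa\tau^k$ is bounded below and $\kappa\tau^l$ above, so $\tau$ is bounded. By symmetry $1/\tau$ is bounded, and then so are $\kappa^{\pm1}$. The limit contradicts Step 2.
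\end{proof}

\begin{Rem}
The difference of two profiles can of course vanish. It is a sum that appears in Section \ref{Sec:Cancel}, because time reversal is anti-symplectic.
\end{Rem}

\subsection{Close encounters}

\begin{Lem}\label{Lem:Close}
Fix a unit vector $v\in\R^4$. For almost every $b\in v^\perp$, the Eguchi--Hanson geodesic with incoming asymptote $b+sv$ escapes in a direction $\pm v'$, and $b\mapsto v'$ is a local diffeomorphism at $b$. For large $b$ we have $v'=v+O(|b|^{-4})$.

Let $\lambda\in\Lambda$. Near any $(\xi,p)$ for which the geodesic with $v=v(p)$ and $b=\pi_v\xi$ escapes non-horizontally, $p'(\lambda+\ep\xi,p)$ converges in $C^1$, as $\ep\to0$, to the momentum of the upward vector $\pm v'$.
\end{Lem}

\begin{proof}
In terms of an invariant orthonormal coframe on the unit three-sphere, the metric is
\[
(1-\varrho^{-4})^{-1}d\varrho^2+\varrho^2(\sigma_1^2+\sigma_2^2)+\varrho^2(1-\varrho^{-4})\sigma_3^2,\qquad\varrho\geq1.
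\]
Put $J_3=\ip b{Iv}$ and $J^2=|b|^2-J_3^2$. Conservation of the angular momenta gives
\[
\dot\varrho^2=(1-\varrho^{-4})(1-J^2\varrho^{-2})-J_3^2\varrho^{-2}.
\]
Unless $J_3=0$ and $J^2\leq1$, the largest zero of the right hand side is simple and exceeds $1$, so the geodesic escapes. The complement of this closed disc in $v^\perp$ is connected. On it $v'$ is analytic in $b$. Indeed, in the variables $1/|y|$, $y/|y|$ and the radial and angular momenta, the geodesic vector field multiplied by $|y|^2$ extends analytically and transversally across infinity. The proof of Lemma \ref{Lem:Far} gives $v'=v-\frac\pi{16}\nabla\phi_\nn(b)+O(|b|^{-5})$, with derivatives. So the Jacobian is not identically zero, and hence is non-zero almost everywhere.

For the last claim, the rescaled metrics converge on compact sets. Along the incoming and outgoing rays $r\geq|t|$ grows linearly, so by \eqref{eq:Metric} the contributions of the two tails are uniformly small in $C^1$.
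\end{proof}

For a function $\psi$ of the momentum and the label, we write $\psi'(x,p,i)=\psi(p',i+1)$.

\begin{Lem}\label{Lem:Rate}
\begin{enumerate}
\item $\limsup_{\ep\to0}\ep^{-3}\mu(\{|p|<p_1\}\setminus\Omega)$ tends to $0$ as $p_1\to1$.
\item For each $\beta>0$ there is $C_{\beta,\Lambda}$ such that for $p_1$ close to $1$, small $\ep$ and $|\psi|\leq1$,
\[
\Big\|\psi-\int\psi\,d\mu\Big\|_2^2\leq\beta+C_{\beta,\Lambda}\,\ep^{-3}\int_\Omega|\psi'-\psi|^2d\mu .
\]
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $b_1\geq b_0$. By Lemma \ref{Lem:Far}, almost every point of the set in question with $b\geq b_1\ep$ has $p_1-|p|=O(\ep^4b^{-4})$. These points have measure $O(\ep^3/b_1)$. For $b<b_1\ep$ use Lemma \ref{Lem:Close} and dominated convergence, and then let $b_1\to\infty$. Since $d\xi\,dp=db\,dv$, the upper limit is bounded by a fixed multiple of the volume of
\[
\{(b,v):\ |dt(v')|\leq\nu_1<dt(v)\},\qquad\nu_1=\sqrt{1-p_1^2}.
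\]
The part with $|b|\geq b_2$ has volume at most $C/b_2$ for large $b_2$, uniformly in $p_1$. The part with $|b|<b_2$ has volume tending to zero with $\nu_1$, because $\{dt(v')=0\}$ is a null set.

(2) By Lemma \ref{Lem:Close}, every point of $B$ lies in a ball $U$ for which there is a ball $U'$, relatively compact in $B$, with the following property. For $p_1$ close to $1$ and small $\ep$, the image of $\mu|_\Omega$ under $(p,p')$ dominates $c\ep^3dp\,dp'$ on $U\times U'$. The last term of the inequality thus bounds the squared $L^2$-distance of $\psi$ from a single constant on $(U\times\{i\})\cup(U'\times\{i+1\})$. Take a closed ball in $B$ of relative volume at least $1-\beta/4$ which contains one of the $U'$. Cover it by finitely many $U$, and compare the constants on overlaps.
\end{proof}

\subsection{Finitely many returns}

\begin{Prop}\label{Prop:Mix}
Let $\delta>0$. For $p_1$ close to $1$ and small $\ep$ there is an integer $n_0\geq1/\delta$ with the following properties, where $n_1=\lceil n_0/\delta\rceil$.
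\begin{enumerate}
\item There is a compact $K^*\subset\Omega$ such that for large $L$ the points with $f^kz\in K^*$ for $0\leq k\leq n_1$ have measure at least $1-\delta$.
\item For every measurable $\varphi\colon Z\to[0,1]$,
\[
\limsup_{L\to\infty}\Big\|\frac1{n_0}\sum_{k=0}^{n_0-1}\varphi\circ f^k-\int\varphi\,d\mu\Big\|_2\leq\frac{\delta^2}2 .
\]
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\Pi$ denote averaging over $x$, and put $\mathcal P\varphi=1_\Omega\cdot(\Pi\varphi)'$. We claim that for $\varphi_0,\dots,\varphi_n\in C_c(\Omega)$,
\begin{equation}\label{eq:Markov}
\lim_{L\to\infty}\int\prod_{k=0}^n\varphi_k\circ f^k\,d\mu=\int\varphi_0\mathcal P(\varphi_1\mathcal P(\cdots\mathcal P\varphi_n))\,d\mu .
\end{equation}
This is the usual argument with standard pairs; compare \cite{Blu}. We prove by induction on $n$ the stronger statement in which $\mu$ is replaced by $dx$ on a graph $p=p_L(x)$ over a fundamental domain of $2\Lambda$, where $p_L$ tends in $C^1$ to a constant $p_0$. By a partition of unity we may assume that $p'(\cdot,p_0)$ is a diffeomorphism near the support of $\varphi_0(\cdot,p_0)$. On the graph, the lifted $x$-component of $f$ divided by $L$ converges in $C^1$ to the diffeomorphism $\nabla\mathcal H(p'(\cdot,p_0))$. So the relevant part of the image consists of graphs of slope $O(1/L)$ over fundamental domains. Each has a preimage of diameter $O(1/L)$, and carries an image density which is constant up to a factor $1+o(1)$. The induction hypothesis holds uniformly on these graphs by compactness. Summing over them proves the claim.

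Let $\beta>0$ be small in terms of $\delta$, and put $n_0=\lceil4C_{\beta,\Lambda}\beta^{-1}\ep^{-3}\rceil$. As $S$ is injective and preserves $\mu$,
\[
\int\mathcal P^n1\,d\mu\geq1-\mu\{|p|\geq p_1\}-n\,\mu(\{|p|<p_1\}\setminus\Omega).
\]
By Lemma \ref{Lem:Rate}(1) we can make this exceed $1-\beta$ for $n\leq n_1+1$. Apply \eqref{eq:Markov} with cutoff functions increasing to $1_\Omega$. This gives (1). By $L^2$-approximation it also shows that, for fixed $|\varphi|\leq1$, $k\leq n_0$ and large $L$, the numbers $\ip\varphi{\varphi\circ f^k}$ and $\ip\varphi{\mathcal P^k\varphi}$ differ by at most $C\beta$.

For (2), subtract the mean from $\varphi$. Given $j\leq n_0$, put $\psi=n_0^{-1}\sum_{k<j}\Pi\mathcal P^k\varphi$. Then $|\psi|\leq1$ and $|\psi-\Pi\mathcal P\psi|\leq2/n_0$, so
\[
\int_\Omega|\psi'-\psi|^2d\mu\leq2\ip\psi{\psi-\Pi\mathcal P\psi}\leq4/n_0 .
\]
By Lemma \ref{Lem:Rate}(2), $\psi$ is within $\sqrt{2\beta}$ of a constant in $L^2$. Hence $n_0^{-1}\sum_{k=1}^j\ip\varphi{\mathcal P^k\varphi}=\ip\varphi{\mathcal P\psi}$ is at most $C\sqrt\beta$. Expanding the square of the norm in (2) bounds it by $C\sqrt\beta+1/n_0$.
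\end{proof}

\section{Hyperbolicity of Typical Geodesics}\label{Sec:Hyp}

We fix $K$, $n_0$ and $n_1$ as in Propositions \ref{Prop:Asym} and \ref{Prop:Mix}, and take $L$ large. We write $z_k=f^kz$, $A_k=Df(z_k)$ and $H=\{dp=0\}$. For $A\in Sp(6,\R)$, let $\sigma(A)=\sigma(A^{-1})$ be the third largest singular value. If $\sigma(Df^n(z))>1$, where $n\in\Z$, the three most contracted directions span a Lagrangian plane $E_n(z)$.

\begin{Def}
$F_N(\eta)$ is the set of $z\in K$ such that
\[
\sigma(Df^n(z))\geq L^{(1-\eta)n}\quad\text{and}\quad\sum_{k=0}^nw(z_k)\leq\eta n\qquad\text{for }1\leq n\leq N.
\]
We put $P_N(\eta)=R(F_N(\eta))$.
\end{Def}

Points of $F_N(\eta)$ have a strongly hyperbolic future, and points of $P_N(\eta)$ a strongly hyperbolic past. On $F_N(\eta)$ we have $\|Df^n\|\leq L^{(1+\eta)n}$ for $n\leq N$.

\subsection{Stable directions}

\begin{Lem}\label{Lem:Stable}
There are absolute constants $\eta_0>0$ and $C_1$ such that the following holds for fixed $\eta\leq\eta_0$ and large $L$, uniformly in $N$.
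\begin{enumerate}
\item If $z\in F_N(\eta)$ and $\xi\in E_N(z)$, then $|Df^n\xi|\leq L^{-(1-6\eta)n}|\xi|$ for $0\leq n\leq N$.
\item On $F_N(\eta)$, the plane $DS_L(E_N(z))$ is a graph $dp'=\mathsf M(z)\,dx'$, where $\mathsf M$ and its Lipschitz constant are $o(1)$.
\item Consider a path in $\inte K$ of length $O(1)$ which starts in $F_N(\eta)$ and is tangent to $E_N$ whenever it lies in $F_N(2C_1\eta)$. Then it lies in $F_N(C_1\eta)$, and its $n$-th image has length at most $L^{-n/2}$ for $1\leq n\leq N$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) A unit vector of $E_n$ has length at most $L^{1-n+2\eta n}$ after $n+1$ steps. Its distance from $E_{n+1}$ is therefore at most $L^{-(2-4\eta)n}$. Summing, $E_N$ is within $2L^{-(2-4\eta)n}$ of $E_n$, which gives (1).

(2) The case $n=1$ of (1) gives $\mathsf M=O(L^{-1+6\eta})$. For solutions $\xi_k$, $\tilde\xi_k$ of the linearized equation along two orbits we have
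\begin{equation}\label{eq:Wronski}
\omega(\xi_{k+1},\tilde\xi_{k+1})-\omega(\xi_k,\tilde\xi_k)=\omega(\xi_{k+1},(\tilde A_k-A_k)\tilde\xi_k).
\end{equation}
Let $z,\tilde z\in F_N(\eta)$ have the same label and distance $d$. Then $|\tilde z_k-z_k|\leq L^{(1+C\eta)k}d$ and $\|\tilde A_k-A_k\|\leq L^{1+(1+C\eta)k}d$ for $k\geq1$. At each step this follows from the definition of $w$ if $|\tilde z_k-z_k|<L^{-w(z_k)}$. Otherwise it follows from the bounds on the diameter of the section and on $\|A_k\|$, $\|\tilde A_k\|$.

Take unit vectors $\xi\in E_N(z)$ and $\tilde\xi\in E_N(\tilde z)$. By (1), the right hand side of \eqref{eq:Wronski} is at most $L^{-(1-C\eta)k}d$ for $k\geq1$. Also $\|Df^N(\tilde z)-Df^N(z)\|\leq L^{(2+C\eta)N}d$. By the perturbation bound for singular subspaces, the images of the two planes at time $N$ are within $L^{(1+C\eta)N}d$ of each other. They are Lagrangian, so $|\omega(\xi_N,\tilde\xi_N)|\leq L^{-(1-C\eta)N}d$. Hence $\omega(\xi_1,\tilde\xi_1)=o(1)d$. By the formula for $T$, this differs from $\omega(DS_L\xi,DS_L\tilde\xi)$ by $O(Ld|\xi_1||\tilde\xi_1|)=o(1)d$. Thus $|\mathsf M(z)-\mathsf M(\tilde z)|=o(1)d$.

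(3) Let $z$ be the initial point, and assume the path lies in $F_N(2C_1\eta)$ up to the point $\tilde z$. By the argument for (1), the images of this part have the stated lengths. Since $L^{-w}$ is $1$-Lipschitz, $\sum_{k\leq n}w(\tilde z_k)\leq2\eta n$. Let $v\in H$ be a unit vector. By (2) there is a unit $\xi\in E_N(z)$ with $|\omega(\xi,v)|\geq c$. Put $\tilde v=DS_L(\tilde z)^{-1}DS_L(z)v$. Then $\tilde v_1-v_1=O(L|\tilde z_1-z_1|)=O(L^{1/2})$, so $\omega(\xi_1,\tilde v_1)=\omega(\xi,v)+o(1)$. For $k\geq1$, \eqref{eq:Wronski} bounds the increments of $\omega(\xi_k,\tilde v_k)$ by $L^{-k/2+C\eta k}$. Thus $|\omega(\xi_n,\tilde v_n)|\geq c/2$, and $|\tilde v_n|\geq L^{(1-7\eta)n}|\tilde v|$ by (1). The vectors $\tilde v$ span a three-dimensional space, so $\tilde z\in F_N(7\eta)$. We take $C_1=7$. The set $F_N(C_1\eta)$ is closed, and $F_N(2C_1\eta)$ is a neighbourhood of it in $K$. The claim follows by continuity.
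\end{proof}

\subsection{Independence of past and future}
On $\Omega$ the functions $(p,p')$, with $p'=p\circ S$, are local coordinates. Choose finitely many disjoint small cubes $Q$ in such coordinates which cover all but measure $\delta$. We require that their doubles are charts inside $\inte K\cap(\iota S)^{-1}(\inte K)$, and that the density of $\mu$ varies by a factor at most $1+\delta$ on each cube. For a set $A$ put
\[
\mathrm b(A)^2=\sum_Q\mu(Q\setminus A)^2/\mu(Q).
\]
This is the squared $L^2$-norm of the function $\varphi$ equal to $\mu(Q\setminus A)/\mu(Q)$ on each $Q$ and to $0$ elsewhere. For large $L$ and all measurable $A,A'$,
\begin{equation}\label{eq:b}
\mathrm b(A\cap A')\leq\mathrm b(A)+\mu(A'^c)^{1/2},\qquad\mathrm b\Big(\bigcup_{k=0}^{n_0-1}f^{\pm k}A\Big)\leq\mu(A^c)+\delta .
\end{equation}
The first inequality is clear. For the second, let $\varphi$ belong to the union. Then $\|\varphi\|_2^2$ is the integral of $\varphi$ over the complement of the union, so
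\[
\|\varphi\|_2^2\leq\int_{A^c}\frac1{n_0}\sum_k\varphi\circ f^{\pm k}d\mu\leq\mu(A^c)^2+\delta^2.
\]
Here Proposition \ref{Prop:Mix}(2) applies uniformly, since $\varphi$ ranges over a bounded subset of a fixed finite-dimensional space.

For $A^+\subset F_N(\eta)$, let $\hat A^+$ consist of the $\tilde z\in F_N(C_1\eta)$ for which some $z\in A^+$ satisfies $|\tilde z_n-z_n|\leq L^{-n/2}$ for $1\leq n\leq N$. For $A^-\subset P_N(\eta)$, define $\hat A^-\subset P_N(C_1\eta)$ by conjugating this operation with $R$.

\begin{Prop}\label{Prop:Indep}
If $2C_1\eta\leq\eta_0$ and $L$ is large, then for all $N$ and all Borel sets $A^\pm$ as above,
\[
\mu\big((\hat A^+\cup\hat A^-)^c\big)\leq\mathrm b(A^+)\,\mathrm b(A^-)+C\delta .
\]
\end{Prop}

\begin{proof}
Work in the double of a cube $Q=U\times U'$. By Lemma \ref{Lem:Stable}(2) and $S_L\to S$, on $F_N(2C_1\eta)$ the plane $E_N$ is a graph $dp'=\mathsf N\,dp$, with $\mathsf N=o(1)$ in the Lipschitz norm. Extend $\mathsf N$ to the whole chart with a bound of the same kind. Given a point $(p,p')\in Q$, move $p$ along the segment to the centre of $U$, and let $p'$ follow by $dp'=\mathsf N\,dp$. Call the final value $\pi^+$. By Gronwall's inequality, $\pi^+-p'=o(1)$ in the Lipschitz norm.

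Two points with the same $\pi^+$ are joined by a broken path of this kind. Put $W^+=\pi^+(A^+\cap Q)$. By Lemma \ref{Lem:Stable}(3),
\[
A^+\cap Q\subset\{\pi^+\in W^+\}\subset\hat A^+.
\]
By \eqref{eq:Rev}, $R$ exchanges $p$ and $p\circ S_L$. So we get in the same way a function $\pi^-$, with $\pi^--p=o(1)$ in the Lipschitz norm, and a set $W^-$. The map $(\pi^-,\pi^+)$ is injective, moves points by $o(1)$ and has Jacobian $1+o(1)$. In terms of it, the conditions $\pi^-\notin W^-$ and $\pi^+\notin W^+$ define a product set. Hence
\[
\frac{\mu(Q\setminus(\hat A^+\cup\hat A^-))}{\mu(Q)}\leq\frac{\mu(Q\setminus A^+)}{\mu(Q)}\cdot\frac{\mu(Q\setminus A^-)}{\mu(Q)}+C\delta .
\]
Sum over $Q$ and use the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The induction}
Put $u=(w+1_{K^c})+(w+1_{K^c})\circ R$. By Lemma \ref{Lem:Weight}, $\int u\,d\mu\leq C\delta$. Set $\gamma=\eta_0/2$. The following estimate is proved in Section \ref{Sec:Cancel}.

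\begin{Thm}\label{Thm:Cancel}
There are absolute constants $\eta_1>0$ and $n_*$ with the following property. Let $\mathcal R_n$ be the set of $z$ such that
\[
\sigma(Df^{\pm n}(z))\geq L^{(1-\eta_1)n},\qquad\sum_{|k|\leq n}u(z_k)\leq\eta_1n,
\]
and the smallest angle between $E_n(z)$ and $E_{-n}(z)$ is at most $L^{-\gamma n}$. If $L$ is large, then $\mu(\mathcal R_n)\leq2^{-n}$ for all $n\geq n_*$.
\end{Thm}

\begin{Thm}\label{Thm:Induction}
Let $\eta$ be small, $\delta$ small in terms of $\eta$, and $L$ large. Then $\beta_N:=\mu(F_N(\eta/2)^c)\leq C_\eta\delta$ for all $N$.
\end{Thm}

\begin{proof}
On $K\cup K^*$, a fixed narrow cone $\mathcal C=\{|dp|\leq c|dx|\}$ is uniformly transverse to $\ker dp'$. So $Df$ preserves it there and expands its vectors by at least $cL$. By Proposition \ref{Prop:Mix}(1), $\beta_{n_1}\leq2\delta$. Since $\beta_N$ increases with $N$, it suffices to prove
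\begin{equation}\label{eq:Boot}
\beta_{2N}\leq C_\eta(\beta_N^2+\delta)\qquad(N\geq n_1).
\end{equation}

\noindent\textbf{Step 1 -- Past and future are rarely both bad:}
We have
\[
F_N(\eta)\supset F_{n_1}(\eta/2)\cap\bigcup_{k=0}^{n_0-1}f^{-k}F_N(\eta/2).
\]
Indeed, for $n>n_1$ the first $k$ steps cost at most a factor $L^{3n_0}\leq L^{\eta n/2}$. Applying $R$ gives the corresponding inclusion for $P_N(\eta)$. By \eqref{eq:b}, both sets have $\mathrm b\leq\beta_N+C\sqrt\delta$. Write $F=F_N(C_1\eta)$, $P=P_N(C_1\eta)$ and $\mathcal D=(F\cup P)^c$. Proposition \ref{Prop:Indep} gives $\mu(\mathcal D)\leq2\beta_N^2+C\delta$.

\noindent\textbf{Step 2 -- Either one is rarely bad:}
Consider the points $z\in F_{n_1}(\eta/2)$ such that
\[
\sum_{|k|\leq3n}(1_{\mathcal D}+u)(z_k)\leq\eta n\quad(n\geq1),\qquad z_k\notin\mathcal R_n\quad(n>n_1,\ 0\leq k\leq n).
\]
By the maximal inequality and Theorem \ref{Thm:Cancel}, the remaining points have measure at most $C_\eta(\beta_N^2+\delta)$. We claim that $z\in F_N(2\gamma)$. This is clear if $z\in F$. As $z\notin\mathcal D$, we may assume $z\in P\setminus F$.

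Fix $n_1<n\leq N$. Let $i$ be the first time in $[0,n]$ with $z_i\in F$, or $i=n+1$ if there is none. Let $j<i$ be the last earlier time with $z_j\in P$. Between $j$ and $i$ the orbit is in $\mathcal D$, so $i-j\leq2\eta n$. By \eqref{eq:Rev} and the bound on $u$,
\[
\sigma(Df^{-k}(z_j))\geq L^{k-C\eta n}\qquad(0\leq k\leq n).
\]
If $i=n+1$, the case $k=j$ gives $\sigma(Df^n(z))\geq L^{n-C\eta n}$. Otherwise $z_i\in F$ gives $\sigma(Df^n(z_j))\geq L^{n-C\eta n}$. We may assume $C\eta\leq\eta_1$. Since $z_j\notin\mathcal R_n$, the angles between $E_n(z_j)$ and $E_{-n}(z_j)$ exceed $L^{-\gamma n}$. A unit vector $v\in E_{-n}(z_j)$ thus has $|Df^{-n}v|\leq L^{-n+C\eta n}$ and $|Df^nv|\geq L^{n-\gamma n-C\eta n}$. Using $\|A_k^{\pm1}\|\leq L^{1+u(z_k)}$ we get
\[
|Df^{-j}v|\leq L^{-j+C\eta n},\qquad|Df^{n-j}v|\geq L^{n-j-\gamma n-C\eta n}.
\]
In both cases $\sigma(Df^n(z))\geq L^{(1-2\gamma)n}$, as claimed. Hence $\mathcal G=F_N(2\gamma)\cap P_N(2\gamma)$ satisfies $\mu(\mathcal G^c)\leq C_\eta(\beta_N^2+\delta)$.

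\noindent\textbf{Step 3 -- Recovering the rate:}
Let $z_i,z_j\in\mathcal G$ with $1\leq k=j-i\leq N$. Let $v\in\mathcal C$ be a vector at $z_i$, and put $v'=Df^kv$. By Lemma \ref{Lem:Stable}(2), $\mathcal C$ is uniformly transverse to $E_k(z_i)$, so $|v'|\geq cL^{(1-2\gamma)k}|v|$. The map $Df^k(Rz_j)$ takes $DR\,v'$ to $DR\,v$, and $DR$ is bounded on $K$. So $DR\,v'$ makes an angle $o(1)$ with $E_k(Rz_j)$, and hence with $\ker dp'$. By \eqref{eq:Rev}, $v'$ makes an angle $o(1)$ with $H$. Thus $Df^k$ preserves and expands $\mathcal C$, by at least $cL$ if $k=1$.

Now assume $\sum_{k=0}^n(1_{\mathcal G^c}+w)(z_k)\leq\eta n/20$ for all $n\geq1$. Then $z\in\mathcal G$. For $n\leq2N$, consecutive visits to $\mathcal G$ in $[0,n]$ are at most $N$ apart, and at least $n-\eta n/10$ such pairs are one step apart. The steps after the last visit lose at most a factor $L^{\eta n/20}$. Hence $Df^n$ expands $H$ by at least $L^{(1-\eta/2)n}$, and $z\in F_{2N}(\eta/2)$. The maximal inequality gives \eqref{eq:Boot}.
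\end{proof}

\subsection{Proof of Theorem \ref{Thm:Main}}
We use a form of Hopf's argument. Let $A$ be any $f$-invariant set, and let $\varphi$ be uniformly continuous with $0\leq\varphi\leq1$ and $\|\varphi-1_A\|_1\leq\delta$. The averages $\varphi_N=N^{-1}\sum_{n=1}^N\varphi\circ f^n$ satisfy the same bound. Put $A^+=F_N(\eta)\cap\{\varphi_N>2/3\}$. By Theorem \ref{Thm:Induction}, $\mu(A\setminus A^+)\leq C_\eta\delta$. So \eqref{eq:b} gives $\mathrm b(A^+)\leq\mu(A^c)+C_\eta\sqrt\delta$. For large $N$, uniform continuity gives $\hat A^+\subset\{\varphi_N>1/3\}$, whence $\mu(\hat A^+\setminus A)\leq3\delta$. The same construction for $RA$ yields a set $A^-\subset P_N(\eta)$ with the same two bounds. By Proposition \ref{Prop:Indep},
\[
\mu(A^c)\leq\mu(A^c)^2+C_\eta\sqrt\delta .
\]
So every invariant set has measure within $C_\eta\sqrt\delta$ of $0$ or $1$. It follows that $f$ has an ergodic component $A$ with $\mu(A^c)\leq C_\eta\sqrt\delta$.

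This component meets $\bigcap_NF_N(\eta)$ in positive measure. Therefore the three largest exponents of $f$ on $A$ lie between $(1-\eta)\log L$ and $(1+\eta)\log L$. The geodesic flow is ergodic on the union $\mathcal A$ of the flow lines through $A$, and its exponents are those of $f$ divided by the mean return time. Choose $\eta$, and then $\delta$, small in terms of $\vartheta$. Lemma \ref{Lem:Weight} and Theorem \ref{Thm:Pesin} now give all three statements. \qed

\section{Proof of the Cancellation Estimate}\label{Sec:Cancel}

We restrict $\mathcal R_n$ to lines and show that it is sparse at many scales. We first fix a small absolute constant $\theta$, then $\eta_1$ small in terms of $\theta$ and $\gamma$, and then $n_*$ large.

\subsection{Good times}
There is a finite family of Lagrangian planes in $\R^6$ such that any two Lagrangian planes are uniformly transverse to one of its members. For $z\in\mathcal R_n$, let $V$ be the first such member for $E_{\pm n}(z)$.

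We attach two \textbf{branches} to $z$. The forward branch is the orbit $z_k=f^kz$, with the planes $W_0=E_n(z)$ and $V_0=V$. The backward branch starts at $\iota z$, applies $T$ once and then $f$, and carries the planes $W_0=\iota E_{-n}(z)$ and $V_0=\iota V$. By \eqref{eq:Rev}, its $k$-th point is $Rf^{-k}z$ for $k\geq1$.

On either branch we write $z_k=(x_k,p_k)$ for the points, $A_k$ for the derivative of the $k$-th map, $A^k=A_{k-1}\cdots A_0$, $W_k=A^kW_0$ and $V_k=A^kV_0$. We put $u_k=u(z_k)$, except that $u_0=1$ for the step $T$. Then $\sum u_k\leq2\eta_1n$ and $\|A^n|_{W_0}\|\leq L^{-n+2\eta_1n}$. By symplectic duality, $A^n$ expands $V_0$ by at least $L^{n-3\eta_1n}$. Define
\[
c_k=u_k+\log_L^+\big(L\|A_k|_{W_k}\|\big)+\log_L^+\big(L\|A_k^{-1}|_{V_{k+1}}\|\big)\qquad(0\leq k<n).
\]
The singular values of $A_k$ lie between $L^{-1-u_k}$ and $L^{1+u_k}$. So the last two terms are at most $3(1+u_k)+\log_L\mathrm{Jac}(A_k|_{W_k})$ and $3(1+u_k)-\log_L\mathrm{Jac}(A_k|_{V_k})$. Jacobians are multiplicative, and hence $\sum c_k\leq C\eta_1n$. In particular, unit vectors $v\in V_0$ and $\xi\in W_0$ satisfy
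\begin{equation}\label{eq:Growth}
\big|\log_L|A^kv|-k\big|\leq C\eta_1n,\qquad\big|\log_L|A^k\xi|+k\big|\leq C\eta_1n.
\end{equation}

Call a time $2\leq j<n$ \textbf{good} if $\sum_{k=j-i}^jc_k\leq\theta i$ for $1\leq i\leq j$. By the maximal inequality, all but $C\eta_1n/\theta$ times are good. Let $G_L$ be defined like $G$, with $S_L$ in place of $S$. At a good time $z_{j-1},z_j\in K$. As $T$ preserves $p$, the bounds on $c_{j-1}$ and $c_j$ show that $V_j$ is within $O(L^{-1+\theta})$ of $H$, and $W_j$ is within $O(L^{-1+\theta})$ of $\{dx=G_L(z_j)\,dp\}$. If $j$ and $j+1$ are both good, it follows that
\begin{equation}\label{eq:Step}
|A_jv|\asymp L|v|\quad(v\in V_j),\qquad|A_j\xi|\asymp L^{-1}|\xi|\quad(\xi\in W_j).
\end{equation}

\subsection{Variation of the contracted plane}

\begin{Lem}\label{Lem:Expand}
Let $j$ be good for a branch starting at $z_0$. Let $e\in V_0$ satisfy $|A^je|=1$, and put $\bar e=dx(A^je)$. There are matrices $Y'$, $Y''$ with $|Y'|\leq L^{1.01j}$ and $|Y''|\leq L^{0.01j}$ such that the following holds.

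Let $1\leq\tau\leq L^{4/5}$ and $|s|\leq\tau$. Assume $j$ is also good for a branch of the same kind starting at $z_0+se$, with planes $\tilde W_0$ and $V_0$. Let $\xi\in W_0$ and $\tilde\xi\in\tilde W_0$ be congruent modulo $V_0$, and put $a=dp(A^j\xi)$. Then $\omega(\tilde\xi,\xi)=\ip{Y_0a}a$ with
\begin{equation}\label{eq:Expand}
Y_0=sY'+s^2Y''+Y_j+O(\tau^3L^{-0.9}),\qquad Y_j=O(1).
\end{equation}
If $|s|$ is less than a constant $s_0>0$, then moreover
\begin{equation}\label{eq:Last}
\begin{aligned}
\tilde z_j&=(x_j+s\bar e,p_j)+O(L^{-0.9}),\\
Y_j&=G_L(x_j+s\bar e,p_j)-G_L(z_j)+O(L^{-0.9}).
\end{aligned}
\end{equation}
\end{Lem}

\begin{proof}
Put $M_k=L^{j-k}$. In estimates at a time $k<j$, the symbol $\lesssim$ hides a factor $M_k^{C\theta}$.

\noindent\textbf{Step 1 -- The orbits:}
Let $z_k(s)$ be the orbit of $z_0+se$, for arbitrary $|s|\leq\tau$, and let $A_k(s)$ be the derivatives along it. We have $|A^ke|\leq M_k^{-1+\theta}$, and we claim $|z_k'(s)|\leq2M_k^{-1+\theta}$ for $k\leq j$. Assume this for $l<k$. Then $|z_l(s)-z_l|\leq M_l^{-1/6}<L^{-u_l}$, so the bounds defining $w$ apply along the curve. In
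\[
z_k'(s)-A^ke=\sum_{l<k}A_{k-1}\cdots A_{l+1}\big(A_l(s)-A_l\big)z_l'(s)
\]
the $l$-th term is at most $2M_k^{-1}M_l^{-1/6+2\theta}$, which proves the claim. In the same way
\[
z_k''(s)=\sum_{l<k}A_{k-1}(s)\cdots A_{l+1}(s)\,A_l'(s)z_l'(s)
\]
has norm at most $8M_k^{-1}(LM_k)^{-1+3\theta}$. The analogous formula for the third derivative has $l$-th term at most $M_k^{-1}M_l^{-2+C\theta}$. For $k=j$ we obtain the first line of \eqref{eq:Last}. For $k<j$ we obtain
\begin{equation}\label{eq:dA}
\|\partial_s^iA_k(s)\|\lesssim LM_k^{-i}\qquad(i=1,2,3).
\end{equation}
The same holds for $A_k(s)^{-1}$, since inversion of symplectic matrices is the restriction of a linear isometry.

\noindent\textbf{Step 2 -- A Riccati equation:}
Take the basis $\xi_a$ of $W_j$ dual to the components of $dp$, and the basis $v_a$ of $V_j$ with $\omega(v_a,\xi_b)=\delta_{ab}$. Transport them backwards along the first branch. At time $k$ they have sizes $\lesssim M_k$ and $\lesssim M_k^{-1}$ respectively. In these symplectic frames, with the $W$-components first, write
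\[
A_k(s)^{-1}=\begin{pmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf A^{-T}+\mathsf C\mathsf A^{-1}\mathsf B\end{pmatrix}.
\]
At $s=0$ this is the identity. With $M=M_k$, \eqref{eq:dA} gives
\begin{equation}\label{eq:Blocks}
|\partial_s^i\mathsf A|\lesssim M^{-i},\qquad|\partial_s^i\mathsf C|\lesssim M^{2-i}\quad(i=1,2,3),\qquad|\mathsf B|\lesssim\tau L^2M^{-3}.
\end{equation}
In particular $\mathsf A$ is close to the identity. Since $j$ is good for both branches, $\tilde W_j$ is the graph over $W_j$ of a matrix $Y_j=G_L(\tilde z_j)-G_L(z_j)+O(L^{-1+\theta})$. This gives $Y_j=O(1)$ and the second line of \eqref{eq:Last}. As long as $\mathsf BY_{k+1}$ is small, $\tilde W_k$ is the graph of
\begin{equation}\label{eq:Riccati}
Y_k=\mathsf C\mathsf A^{-1}+\mathsf A^{-T}Y_{k+1}(\mathsf A+\mathsf BY_{k+1})^{-1}.
\end{equation}

\noindent\textbf{Step 3 -- Taylor expansion:}
Let dots denote derivatives at $s=0$. Define $Y'_j=Y''_j=0$ and
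\[
Y'_k=Y'_{k+1}+\dot{\mathsf C},\qquad Y''_k=Y''_{k+1}+\tfrac12\ddot{\mathsf C}-\dot{\mathsf C}\dot{\mathsf A}-\dot{\mathsf A}^TY'_{k+1}-Y'_{k+1}\dot{\mathsf A}.
\]
By \eqref{eq:Blocks}, $|Y'_k|\lesssim M_k$ and $|Y''_k|\lesssim1$. Put $\mathcal E_k=Y_k-Y_j-sY'_k-s^2Y''_k$, and assume $|\mathcal E_{k+1}|\leq\tau^3L^{-0.9}$. Then
\[
|Y_{k+1}-sY'_{k+1}|\lesssim\tau^2,\qquad|Y_{k+1}|\lesssim\tau M/L,\qquad|\mathsf BY_{k+1}|\lesssim\tau/M.
\]
For $k=j-1$ we used $Y_j=O(1)$, and otherwise $M\geq L^2$. Since $\tau/M\leq M^{-1/5}$, formula \eqref{eq:Riccati} is valid. Dropping $\mathsf B$ from it costs $\lesssim|\mathsf B||Y_{k+1}|^2\lesssim\tau^3/M$. Expanding the rest by Taylor's formula and \eqref{eq:Blocks} gives $|\mathcal E_k-\mathcal E_{k+1}|\lesssim\tau^3/M$. For small $\theta$ these errors sum to less than $\tau^3L^{-0.9}$, so the induction continues down to $k=0$. Take $Y'=Y'_0$ and $Y''=Y''_0$.
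\end{proof}

\subsection{Sparseness at one scale}
Fix a unit vector $e$ in each of the planes $V$. On the backward branch we use $\iota e$ in its place. For $z\in\mathcal R_n$, write $E_{\pm n}(z)$ as graphs over $V^\perp$ of bounded symmetric matrices $U_\pm$, using $\omega$ to identify $V$ with the dual of $V^\perp$. Then $U=U_+-U_-$ has an eigenvalue which is $O(L^{-\gamma n})$.

The three intervals $(L^{-10m},L^{-m/20})$, for $m=\lfloor1000^{-i}\gamma n\rfloor$ and $i=1,2,3$, are disjoint and lie above the modulus of this eigenvalue. So for one of these $m$ the interval contains the modulus of no eigenvalue. We take the first such $m$, and call the eigenvalues of modulus at most $L^{-10m}$ \textbf{small}. There is at least one.

Call an integer $l\in[m,2m]$ \textbf{usable} if, on both branches, the first time $j$ with $|A^je|\geq L^l$ and its neighbours $j\pm1$ are good. At most $2+u_{j-1}$ integers $l$ have the same first time $j$. So for small $\eta_1$ at least $m/2$ integers are usable.

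The \textbf{type} of $z$ consists of $V$, $m$, the number of small eigenvalues, the two sets of good times and the set of usable integers. There are at most $C8^n$ types. Fix a type and a segment of bounded length in the direction $e$. Let $\Gamma$ be the set of points of $\mathcal R_n$ of this type on the segment.

\begin{Lem}\label{Lem:Sparse}
Let $\alpha>0$ and let $L$ be large in terms of $\alpha$. For every $z\in\Gamma$ and every usable $l$ there is $\rho\in[L^{-l-2},L^{-l}]$ such that the $\rho/L$-neighbourhood of $\{\tilde z\in\Gamma:|\tilde z-z|\leq\rho\}$ in the line has length at most $\alpha\rho$.
\end{Lem}

\begin{proof}
Take a sequence of counterexamples with $L\to\infty$, and pass to subsequences freely. Let $\zeta$ be a unit eigenvector of $U(z)$ with small eigenvalue. On each branch, let $\xi\in W_0$ be the vector lying over $\zeta$ (over $\iota\zeta$ on the backward branch). Let $j$ be the first time belonging to $l$, and put $\varpi=|A^je|$ and $a=dp(A^j\xi)$. We mark the branches by $\pm$.

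The argument is symmetric in the two branches, so assume $\varpi_+|a_+|\geq\varpi_-|a_-|$. By \eqref{eq:Step}, both $\varpi_\pm$ lie between $L^l$ and $O(L^{l+1})$. Moreover, changing $j_-$ by one changes $\varpi_-$ by a factor $\asymp L^{\pm1}$, and $\varpi_-|a_-|$ by a bounded factor. We may therefore arrange that
\begin{equation}\label{eq:Matched}
L^{-1/4}\leq\tau:=\varpi_-/\varpi_+\leq L^{4/5},\qquad|a_-|^2/|a_+|^2=O(\tau^{-2}),
\end{equation}
and that $\tau$ has a limit in $[0,\infty]$. Fix $0<s_1<\min(1,s_0)$, with $s_1\lim\tau<s_0$ if the limit is finite, and put $\rho=s_1/\varpi_+$. Let $\Gamma_L$ be the set of $s\in[-s_1,s_1]$ with $z+se/\varpi_+\in\Gamma$, and let $U(s)$ be the matrix at this point.

Lemma \ref{Lem:Expand} applies at these points, with parameter $s$ on one branch and $\tau s$ on the other. By \eqref{eq:Growth}, $|j_\pm-l|\leq C\eta_1n$, which is a small fraction of $m$. Hence $|a_+|^2\geq\rho^{2.1}$, and on $\Gamma_L$
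\[
U(s)=U(0)+sU'+O(\rho^{1.9}),\qquad|U'|\leq\rho^{0.9},
\]
with $U'$ independent of $s$. Decompose into blocks, where the index $2$ denotes the sum of the small eigenspaces of $U(0)$ and $1$ its orthogonal complement. Then $\|U_{11}(0)^{-1}\|\leq\rho^{-0.1}$. For $s\in\Gamma_L$, the matrix $U(s)$ is $O(\rho^3)$ on a subspace of the same dimension as the second block. This subspace projects almost isometrically onto that block. So the Schur complement $U_{22}-U_{21}U_{11}^{-1}U_{12}$ is $O(\rho^3)$, and
\begin{equation}\label{eq:Schur}
\ip{U(s)\zeta}\zeta=s^2\ip{U_{11}(0)^{-1}U'_{12}\zeta}{U'_{12}\zeta}+O(\rho^{2.5}).
\end{equation}
If all eigenvalues are small, the quadratic term is absent.

On the other hand, $\ip{(U_+(s)-U_+(0))\zeta}\zeta$ is the quantity $\omega(\tilde\xi,\xi)$ of Lemma \ref{Lem:Expand} for the forward branch. Since $\iota^*\omega=-\omega$, this quantity for the backward branch is $-\ip{(U_-(s)-U_-(0))\zeta}\zeta$. So $\ip{(U(s)-U(0))\zeta}\zeta$ is the \emph{sum} of the two expansions \eqref{eq:Expand}.

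Divide by $|a_+|^2$. The forward error term is $O(L^{-0.9})$. By \eqref{eq:Matched} the backward one is $O(\tau^{-2}\max(1,\tau)^3L^{-0.9})=o(1)$. By \eqref{eq:Last}, the forward term $Y_j$ converges, up to a constant, to a profile $q_+$. For the backward term $Y_j$ there are three cases.
\begin{itemize}
\item If $\tau\to\infty$, it is $O(\tau^{-2})$.
\item If $\tau\to0$, it is a quadratic polynomial plus $o(1)$, by \eqref{eq:Last} and Taylor's formula.
\item Otherwise it converges, up to a constant, to a profile or to zero.
\end{itemize}
Comparing with \eqref{eq:Schur}, we find polynomials $\wp_L$ of degree at most two with
\[
q_++q_-+\wp_L=o(1)\quad\text{uniformly on }\Gamma_L,
\]
where $q_-$ is a profile or zero.

Let $\Gamma_\infty$ be a Hausdorff limit of the closures of the $\Gamma_L$. Since the lemma is assumed to fail, $\Gamma_\infty$ has positive length. Hence the $\wp_L$ are bounded and subconverge to a polynomial $\wp$. The function $q_++q_-+\wp$ vanishes on $\Gamma_\infty$, and so to infinite order at an accumulation point $s_*$. The times $j_\pm$ are good for all points of $\Gamma$. So by \eqref{eq:Last}, the germs of $q_\pm$ at $s_*$ are profiles at points of $K$, unless $q_-=0$. This contradicts Proposition \ref{Prop:Asym}.
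\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Cancel}]
Let $\ell(l)$ be the length of the $L^{-l}$-neighbourhood of $\Gamma$ in its line. For usable $l$, cover $\Gamma$ by finitely many of the intervals from Lemma \ref{Lem:Sparse}, with multiplicity at most two. Their radii sum to at most $\ell(l)$, so $\ell(l+3)\leq\alpha\,\ell(l)$. There are at least $m/6$ usable integers with mutual distances at least $3$. Hence $\Gamma$ has length $O(\alpha^{m/6})$, where $m\geq10^{-10}\gamma n$. Integrate over the lines and sum over the types. For small $\alpha$, independent of $n$, the result is at most $2^{-n}$.
\end{proof}

\section{Discussion and Outlook}

\subsection{The remaining geodesics}
Theorem \ref{Thm:Main} does not assert that the flow is ergodic. An elliptic closed geodesic satisfying the KAM conditions would produce a set of positive measure outside $\mathcal A$, and nothing in our proof excludes this. Several steps use compactness, so we get no explicit value for $L_0$.

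\subsection{Other degenerations}
The long neck supplies the large expansion rate on which the induction rests. We do not know how to treat a fixed torus with $\ep\to0$, or whether every Ricci-flat K3 surface has positive Liouville entropy. Apart from the reversibility \eqref{eq:Rev}, Sections \ref{Sec:Hyp} and \ref{Sec:Cancel} use the geometry only through Lemma \ref{Lem:Weight} and Propositions \ref{Prop:Asym} and \ref{Prop:Mix}. It would be interesting to verify these statements for other manifolds with a long flat neck.

\appendix

\section{Proof of the Metric Estimates}\label{App:Metric}

We prove Proposition \ref{Prop:Metric}. Until its last paragraph, constants in this appendix are independent of $\ep$. Let $\mathcal U$ be the even, $\Lambda$-periodic harmonic function on $\R^4\setminus(\Lambda\times\{0\})$ of linear growth with $\mathcal U=-\frac12|y|^{-2}+O(|y|^2)$ near $0$. By Fourier expansion in $x$, it is an affine function of $|t|$ up to exponentially small terms. Its complex Hessian is $h$, which gives the first bound in \eqref{eq:Metric}.

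Use the potential \eqref{eq:EH} for $r\leq\ep^{1/2}$ and $|y|^2+\ep^4\mathcal U$ for $r\geq2\ep^{1/2}$, and interpolate with a cutoff function. In the transition region the two potentials differ by $O(\ep^4r^2+\ep^8r^{-6})=O(\ep^5)$. The relative error in the volume form vanishes for $r\leq\ep^{1/2}$ and is $O(\ep^8r^{-8})$ elsewhere. So it is $O(\ep^{11/2}\min(r^{-3},r^{-5}))$, with corresponding bounds on derivatives.

Let $\bar r=\max(r,\ep)$. By \cite[Lemmas 1.1 and 1.2]{BM}, with weights $a=3$ and $b=1$, the Laplacian has an inverse which is bounded uniformly in $\ep$ in weighted H\"older norms. It takes functions of size $\min(\bar r^{-3},\bar r^{-5})$ to functions of size $\min(\bar r^{-1},\bar r^{-3})$, plus a multiple of a fixed function equal to $|t|$ on the end. The proof there does not use the shape of the lattice. Our approximate metric differs from the one used there by $O(\ep^2)$ in scale-invariant norms, and $|t|$ is pluriharmonic on the end, so the estimate carries over.

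The quadratic term of the Monge--Amp\`ere equation has norm $O(\ep^{-3})$ in these spaces. The contraction principle gives a solution of norm $O(\ep^{11/2})$. Apply Schauder estimates on balls of radius comparable to $\bar r$, lifted to $\R^4$ on the end. The $k$-th derivative of the correction to the metric is then $O(\ep^{11/2}\bar r^{-k}\min(\bar r^{-3},\bar r^{-5}))$. This proves \eqref{eq:Metric} and the convergence to the Eguchi--Hanson metric. On the end, the potential $\phi$ of $g_\ep-g_0$ satisfies $\Delta\phi=O(|\partial\bar\partial\phi|^2)$. Separation of variables shows that it is affine in $|t|$ up to exponentially small terms, as noted after \cite[Theorem 1.4]{BM}. We discard the affine part.

Now fix $\ep$. The metric $g$ on $X$ solves the Monge--Amp\`ere equation up to $O(e^{-cL})$ in every $C^k$. It has uniformly bounded geometry, and it is uniformly equivalent to a cylinder of length $L$ with two fixed caps. So its first eigenvalue is at least $cL^{-2}$, and the inverse Laplacian on functions of mean zero is bounded by a power of $L$ in each H\"older norm. The contraction principle and uniqueness give $\|\tilde g-g\|_{C^k}=O(e^{-cL})$. \qed

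\section{Parameter Independence}\label{App:Param}

We prove Lemma \ref{Lem:Weight}. The point is that $C$ depends on neither $\ep$ nor $K$. Let $\tau(z)$ be the return time, and put $\kappa=1/\max(1,\dist(t,L\Z))$. Normalize the Liouville measure so that it equals $ds\,d\mu$ on the flow lines through the section. Then the total integrals of $1/L$ and of $\kappa/(2\log L)$ both tend to $3\pi/4$. For $z\in K$, the integrals of these two functions over the orbit segment from $z$ to $f(z)$ both tend uniformly to
\[
\tfrac12\big(\nu(p)^{-1}+\nu(p')^{-1}\big).
\]
We have $\int_Z\nu^{-1}d\mu=3\pi/4$, and a set of measure $3\beta^2$ contributes at most $C\beta$ to this integral. Hence:
\begin{itemize}
\item[$(*)$] If $\mu(A^c)\leq\beta^2$ and $\beta\geq\delta$, the segments starting in $A\cap K$ carry all but a fraction $C\beta$ of the integrals of $1$ and of $\kappa$.
\end{itemize}
This gives the statements about $\mathfrak m(\mathcal A)$ and the mean return time.

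Where $\kappa<1$, both the curvature and $|d\kappa|$ are at most $C\kappa^2$. So for a normal Jacobi field $J$, the logarithmic derivative of $\kappa^2|J|^2+|J'|^2$ is bounded in modulus by
\[
\bar\kappa=C\kappa+C_{\ep,\Lambda}1_{\{\kappa=1\}}.
\]
The second term has $\mathfrak m$-integral $O(1/L)$. With $(*)$ and the ergodic theorem, this gives the bound for the exponents on $\mathcal A^c$.

It remains to bound $w$. Let $d(z)$ be the minimum of $1$ and the distance from the orbit segment to the set of unit vectors tangent to $\Sigma$. This set has codimension two, so its $2\varrho$-neighbourhood has Liouville measure $O(\varrho^2)$. A segment with $d<\varrho$ either has an endpoint in this neighbourhood or spends time at least $c\varrho$ in it. Hence $\mu\{d<\varrho\}=O(\varrho)$ and $\int\log(1/d)\,d\mu=O(1)$.

Put
\[
\mathcal M=(2+\tau)\,L\,d^{-1}\exp\int_0^\tau\bar\kappa\,ds.
\]
The linearized flow between any two times in $[0,\tau]$ has norm at most $\mathcal M$. The geometry is uniformly bounded. So variation of constants bounds the first four derivatives of the flow by $\mathcal M^C$ on a ball of radius $\mathcal M^{-C}$. The segment comes within $cd^2$ of $\Sigma$ only near its endpoints, where it crosses at an angle at least $cd$. Hence the first return map is smooth on a ball of this kind. It obeys bounds of the same form, as do our coordinate changes. Thus $w\leq C\log_L\mathcal M$.

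We have $\log(2+\tau)\leq\log L+(2+\tau)/L$ and $\int\tau\,d\mu=O(L)$. Using $w=o(1)$ on $K$, and $(*)$ with $\beta=\delta$, we conclude that
\[
\int w\,d\mu\leq C\mu(K^c)+\frac C{\log L}\int_{K^c}\int_0^\tau\kappa\,ds\,d\mu+o(1)\leq C\delta .\qquad\qed
\]

\end{document}
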